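\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\TT{\mathbb T}
\def\CC{\mathcal C}
\def\BB{\mathcal B}
\def\Iw{\mathcal I}
\def\MM{\mathcal M}
\def\ZZ{\mathcal Z}
\def\ga{\mathfrak a}
\def\bs{\backslash}
\def\eps{\varepsilon}
\def\LJ{{\bf LJ}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Stabilization in non-zero characteristic]{Stabilization of the discrete trace formula and the Jacquet--Langlands correspondence for global fields of non-zero characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
\noindent{\bf Abstract:} Let $G$ be a connected reductive group over a global field of non-zero characteristic. We prove that the discrete part of the trace formula of $G$ is a sum of stable distributions on the elliptic endoscopic groups of $G$. There is no restriction on the group, the characteristic or the automorphic representations. The test functions have regular support at finitely many places and are spherical elsewhere. The proof recovers the discrete part from the elliptic regular terms by a limit at one split place, and uses neither the fine geometric expansion nor the weighted fundamental lemma. We deduce the global Jacquet--Langlands correspondence, multiplicity one and strong multiplicity one for all inner forms of $GL_n$.

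\medskip
\noindent{\bf R\'esum\'e :} Nous stabilisons la partie discr\`ete de la formule des traces de tout groupe r\'eductif connexe sur un corps de fonctions, pour des fonctions \`a support r\'egulier en un nombre fini de places et sph\'eriques ailleurs. Il en r\'esulte la correspondance de Jacquet--Langlands globale et les th\'eor\`emes de multiplicit\'e un pour toutes les formes int\'erieures de $GL_n$.

\tableofcontents}

\section{Introduction}

Let $F$ be a global field of characteristic $p>0$, $\A$ its ring of ad\`eles and $G$ a connected reductive group over $F$. We fix a central torus $Z$ of $G$ containing the maximal split central torus $A_G$, and a unitary character $\chi$ of $Z(F)\bs Z(\A)$. We write $I^G$ for the {\it discrete part of the trace formula}. It is the trace on the discrete spectrum of $L^2(G(F)\bs G(\A),\chi)$, plus some traces of intertwining operators recalled in (\ref{Idisc}).

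Let $S$ be a finite non-empty set of places outside which $G$ and $\chi$ are unramified. We write $\CC(G)$ for the span of the test functions $\otimes f_v$ such that

-- for $v\in S$, $f_v$ is supported in the strongly regular semisimple set,

-- for $v\notin S$, $f_v$ is bi-invariant under a hyperspecial subgroup.

\noindent Thus at the places of $S$, which may be taken as large as we like, characters are regarded as functions on the regular set. A linear form on $\CC(G)$ is {\it stable} if it vanishes on $f$ whenever the stable orbital integrals of $f_{S'}$ vanish for all large finite sets of places $S'$. Every $f\in\CC(G)$ has a Langlands--Shelstad transfer $f^H\in\CC(H)$ to every elliptic endoscopic group $H$ (see \ref{endo}, where the usual constant $\iota(G,H)$ is also defined). Our main result is the following.

\begin{theo}\label{main}
There is a unique way to attach to each triple $(G,Z,\chi)$ with $G$ quasi-split a stable linear form $SI^G$ on $\CC(G)$ so that, for every triple $(G,Z,\chi)$, quasi-split or not, and every $f\in\CC(G)$,
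\begin{equation}\label{stab}
I^G(f)=\sum_H\iota(G,H)\,SI^H(f^H).
\end{equation}
The sum is over the classes of elliptic endoscopic data of $G$, and has finitely many non-zero terms.
\end{theo}

Now let $D$ be a central division algebra of dimension $d^2$ over $F$, and put $n=rd$, $G=GL_n$ and $G'=GL_r(D)$. An irreducible unitary representation $\pi_v$ of $G(F_v)$ is {\it compatible} if its character does not vanish identically on the regular semisimple elements that correspond to elements of $G'(F_v)$. There is then a unique irreducible unitary representation $\LJ(\pi_v)$ of $G'(F_v)$ whose character agrees, up to a constant sign, with that of $\pi_v$ on corresponding elements ([BHLS]). This extends the local correspondence of Badulescu ([Ba1]). A {\it discrete series} is an irreducible subrepresentation of the automorphic $L^2$-space, for some unitary central character.

\begin{theo}\label{JL}
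a) The map $\pi\mapsto\otimes_v\LJ(\pi_v)$ is a bijection from the set of discrete series of $G(\A)$ that are compatible at every place onto the set of discrete series of $G'(\A)$.

b) Every discrete series of $G'(\A)$ has multiplicity one.

c) Two discrete series of $G'(\A)$ that are isomorphic at almost every place are equal.
\end{theo}

Over number fields, (\ref{stab}) is the main global consequence of Arthur's stabilization ([A4]), and Theorem \ref{JL} is due to Badulescu and Badulescu--Renard ([Ba2], [BRe]), who start from the comparison of Arthur and Clozel. Over function fields, Theorem \ref{JL} was proved for $n=2$ in [JL] and for $r=1$ by Badulescu and Roche ([BRo]), who explain that the lack of an invariant trace formula confines them to that case. Labesse and Lemaire ([LL]) have established the non-invariant trace formula, with its fine spectral expansion, for all groups. They pose the problem of stabilizing it, and note that in arbitrary characteristic only the transfer of [JL] and the case of $SL_2$ had been treated.

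Arthur's method starts from the fine geometric expansion and needs the transfer of all functions and the weighted fundamental lemma. We shall use only the sum $J^G(f)$ of the elliptic strongly regular terms, which was stabilized by Langlands. Choose a place $u$ where $G$ splits, and replace $f_u$ by the characteristic function of the Iwahori double coset of $\lambda(\varpi)^\ell$, where $\lambda$ is a generic cocharacter. For large $\ell$ the geometric side reduces to $J^G$, by the product formula. Such {\it regular functions} were introduced by Flicker and Kazhdan ([Fl], [FK]), and used in small rank or together with a cuspidal component that removes the continuous spectrum. Close variants appear in the work of Labesse and Hales on the fundamental lemma ([Lab], [Hal]). Here the whole continuous spectrum is present, and we have to find $I^G$ in the behaviour of the spectral side as $\ell\to\infty$. There are three difficulties.

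-- A discrete representation contributes terms $\lambda(t)^\ell$, where $t$ runs over its exponents at $u$. The continuous spectrum can contribute terms of the same form, or larger ones. We therefore look only at a {\it dominant} exponent $t_0$, and take $\lambda$ close to the direction of its real part. The families that miss $t_0$ are removed by a polynomial, and those that meet it away from the unitary axis become negligible.

-- The families that meet $t_0$ on the unitary axis can survive in the limit. We compute the weighted characters of regular functions exactly, and find that what survives is a combination of the $I^L$, for $L$ a proper Levi subgroup, with coefficients given by solid angles. This combination is stabilized by induction, with a counting argument modelled on [A3].

-- Regular functions do not distinguish a spherical representation from its conjugates under the adjoint group. This is settled by the choice of $u$.

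Let us be precise about the scope of Theorem \ref{main}. It concerns the discrete part only, for functions in $\CC(G)$, and we do not show that $SI^G$ is a combination of irreducible characters. We use the spectral expansion of [LL] and the ordinary fundamental lemma, which Bartling and Ito ([BI]) have deduced in every characteristic from the work of Ng\^o, Waldspurger and Hales. The fundamental lemma is not needed for Theorem \ref{JL}.

In the second section we state the known results that we use. The third section is local. In the fourth we prove the limit formula (Theorem \ref{limit}), which is the central step. The fifth and sixth sections contain the proofs of Theorems \ref{main} and \ref{JL}. Some of the facts on endoscopy in the second section are usually written for number fields, and the appendix explains why they hold over $F$.

\section{Preliminaries on the trace formula and on endoscopy}

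Test functions are smooth, compactly supported modulo $Z(\A)$, and transform under $Z(\A)$ by $\chi^{-1}$. They always come with a Haar measure on $G(\A)/Z(\A)$, and $e_K$ denotes the unit of the Hecke algebra of a compact open subgroup $K$. We write $\Gamma$ for the absolute Galois group of $F$, $G^*$ for the quasi-split inner form of $G$, and $i_P$ for normalized induction.

\subsection{The spectral expansion}
Levi subgroups are defined over $F$ and contain a fixed minimal one $M_0$. Sums over Levi subgroups are sums over their conjugacy classes. For a Levi subgroup $L$, let $\mathcal P(L)$ be the set of parabolic $F$-subgroups with Levi component $L$, and put $W(L)={\rm Norm}_{G(F)}(L)/L(F)$. Let $V_L=X^*(L/Z)_F\otimes\R$, and let $\ga_L$ be its dual, with a fixed Haar measure. For $z\in V_{L,\C}$ we write $\pi_z$ for the twist of a representation $\pi$ of $L(\A)$ by the character attached to $z$. If $z$ is a rational character, this is $\pi\otimes|z|$.

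The discrete part of the trace formula is
\begin{equation}\label{Idisc}
I^G(f)=\sum_M\frac1{|W(M)|}\sum_{w}\frac1{|\det(w-1\mid\ga_M)|}\sum_{\sigma\simeq w\sigma}\tr\big(M_P(w)\,i_P(\mathcal A_\sigma,f)\big).
\end{equation}
Here $P\in\mathcal P(M)$, and $w$ runs over the elements of $W(M)$ with no non-zero fixed vector in $\ga_M$. The representation $\sigma$ runs over the discrete series of $M(\A)$ on which $Z(\A)$ acts by $\chi$, $\mathcal A_\sigma$ is its isotypic component, and $M_P(w)$ is the global intertwining operator, which is unitary. For $f$ of given level the sum is finite ([MW2]). We write $I^G(f)=\sum_\pi a^G(\pi)\tr\pi(f)$, with $\pi$ irreducible and unitary. The coefficients $a^G(\pi)$ do not depend on $Z$. They are invariant under $F$-automorphisms of $G$, and $a^L(\pi_z)=a^L(\pi)$ for $z\in iV_L$.

The {\it limit} of a $(G,L)$-family $(c_{P'}(\Lambda))_{P'\in\mathcal P(L)}$ is, as in [A1, \S6],
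$$\lim_{\Lambda\to0}\ \sum_{P'}c_{P'}(\Lambda)\,\vol(\ga_L/\mathbb Z\Delta_{P'}^\vee)\prod_{\alpha\in\Delta_{P'}}\langle\Lambda,\alpha^\vee\rangle^{-1}.$$
If $a^L(\pi)\neq0$, the intertwining operators $M_{P'|P}(\pi_z)$ are holomorphic and unitary on $iV_L$. We write $\MM_L(\pi,P)$ for the limit of the family $M_{P'|P}(\pi)^{-1}M_{P'|P}(\pi_\Lambda)$.

\begin{prop}[Labesse--Lemaire]\label{spec}
Let $f$ be a test function such that $f(x^{-1}yx)=0$ for all $x\in G(\A)$, all proper parabolic $F$-subgroups $P$ and all $y\in P(F)N_P(\A)$. Then
\begin{multline}\label{speceq}
\int_{G(F)Z(\A)\bs G(\A)}\ \sum_{\gamma\in G(F)/Z(F)}f(x^{-1}\gamma x)\,dx\\
=\sum_L\frac1{|W(L)|}\int a^L(\pi)\tr\big(\MM_L(\pi,P)\,i_P(\pi,f)\big)\,d\pi .
\end{multline}
Here $P\in\mathcal P(L)$, and $\pi$ runs over the irreducible unitary representations of $L(\A)$ on which $Z(\A)$ acts by $\chi$. The measure $d\pi$ is given locally, through $z\mapsto\pi_z$, by the measure on $iV_L$ dual to that of $\ga_L$. For $f$ of given level only finitely many orbits of $iV_L$ contribute, and they are compact.
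\end{prop}

This is the fine spectral expansion of [LL, ch.~14], with the terms grouped according to $L$ and the central character fixed by Fourier inversion. In general the truncated integral is an exponential polynomial in the truncation parameter, and the expansion computes a value of the associated limit polynomial. Under our hypothesis the truncated kernel is the kernel itself, so this polynomial is the constant on the left of (\ref{speceq}).

\subsection{Endoscopy}\label{endo}
We follow the conventions of [A5, \S3.2]. For each elliptic endoscopic datum $H$ unramified outside $S$, we choose a central extension $H_1$ of $H$ by an induced torus and an $L$-embedding into ${}^LH_1$, both unramified outside $S$. For $H=G^*$ we take $H_1=H$. The inverse image $Z_1$ of $Z$ in $H_1$ carries a unitary character $\chi_1$ determined by $\chi$. Objects attached to $(H_1,Z_1,\chi_1)$ are written $\CC(H)$, $SI^H$, and so on. Put
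$$\tau(G)=\frac{|\pi_0(Z(\hat G)^\Gamma)|}{|\ker^1(F,Z(\hat G))|},\qquad \iota(G,H)=\frac{\tau(G)}{\tau(H)\,|{\rm Out}_G(H)|}.$$

Let $J^G(f)$ be the left side of (\ref{speceq}) with $\gamma$ restricted to the elliptic strongly regular elements. For $G$ quasi-split put
$$SJ^G(f)=\sum_\gamma\frac{\tau(G)}{\tau(T_\gamma)}\,\frac{\vol\big(T_\gamma(F)Z(\A)\bs T_\gamma(\A)\big)}{|Z(F)_\gamma|}\,SO_\gamma(f).$$
The sum is over the stable classes of such elements modulo $Z(F)$. The torus $T_\gamma$ is the centralizer of $\gamma$, the group $Z(F)_\gamma$ is the stabilizer of its stable class, and $SO_\gamma$ is the adelic stable orbital integral.

\begin{prop}\label{ell}
a) Every $f\in\CC(G)$ has a transfer $f^H\in\CC(H)$. It is zero unless $H$ belongs to a finite set of data unramified outside $S$, which depends only on the support of $f$ at $S$. At $v\notin S$ the transfer is given by restriction of Satake transforms, up to a constant which is $1$ for almost all $v$.

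b) Let $f$ be a test function that has a transfer to every $H$, and has strongly regular support at some place. Then $J^G(f)=\sum_H\iota(G,H)\,SJ^H(f^H)$.
\end{prop}

Every $H\neq G^*$ has fewer roots than $G$. Suppose that Theorem \ref{main} is known for groups with fewer roots than $G$, and that $G$ is quasi-split. We must then put
\begin{equation}\label{defS}
SI^G(f)=I^G(f)-\sum_{H\neq G}\iota(G,H)\,SI^H(f^H),
\end{equation}
which gives the uniqueness. The distribution $I^G$ is compatible with isomorphisms, with pull-back along central extensions by induced tori, and with twists by the unitary characters coming from $H^1(W_F,Z(\hat G))$. By induction so is $SI^G$. Comparing two choices of $H_1$ through their fibre product, one sees that $SI^H(f^H)$ does not depend on our choices. What has to be proved is that $SI^G$ is stable, and that (\ref{stab}) holds when $G$ is not quasi-split.

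\subsection{Levi subgroups}\label{levi}
Let $f_L$ be the constant term of $f\in\CC(G)$ along some $P\in\mathcal P(L)$. At $v\notin S$ we form it with a hyperspecial subgroup under which $f_v$ is invariant. Put $Z_L=ZA_L$. For each unitary automorphic character $\chi_L$ of $Z_L$ extending $\chi$, integration of $f_L$ against $\chi_L$ gives an element $f_{L,\chi_L}$ of $\CC(L)$.

The group $\ZZ_L^G=Z(\hat L)^\Gamma/Z(\hat G)^\Gamma$ is a complex torus of dimension $\dim\ga_L$. It is not changed by central extensions. Let $L$ be a Levi subgroup of $G^*$, and $L'$ an elliptic endoscopic datum of $L$ with semisimple element $s'$, normalized as in [A3]. Each $s\in s'Z(\hat L)^\Gamma/Z(\hat G)^\Gamma$ defines an endoscopic datum $H_s$ of $G$ which has $L'$ as a Levi subgroup. The natural map $\ZZ_L^G\to\ZZ_{L'}^{H_s}$ is surjective, and is an isogeny exactly when $H_s$ is elliptic. In that case the inverse of its degree is
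$$\iota_{L'}(G,H_s)=|Z(\hat L')^\Gamma/Z(\hat L)^\Gamma|\ |Z(\hat H_s)^\Gamma/Z(\hat G)^\Gamma|^{-1}.$$
Otherwise we put $\iota_{L'}(G,H_s)=0$.

\begin{prop}\label{desc}
a) If $L$ comes from a Levi subgroup of $G$, also written $L$, then $(f^{H_s})_{L'}$ is a transfer of $f_L$. If not, the stable orbital integrals of $(f^{H_s})_{L'}$ vanish.

b) {\rm ([A4, I, Lemma 10.2])} Let $b$ be a finitely supported function on the isomorphism classes of pairs formed by an elliptic endoscopic datum $H$ and a Levi subgroup $L'$ of $H$. Then
$$\sum_H\iota(G,H)\sum_{L'\subset H}\frac{b(H,L')}{|W(L')|}=\sum_{L\subset G^*}\frac1{|W(L)|}\sum_{L'}\iota(L,L')\sum_s\iota_{L'}(G,H_s)\,b(H_s,L').$$
On the right, $L'$ runs over the elliptic endoscopic data of $L$.
\end{prop}

\section{Some results of harmonic analysis at a split place}

In this section $u\notin S$ is a place at which $G$ splits, and groups are identified with their $F_u$-points. Let $O$ be the ring of integers of $F_u$, $\varpi$ a uniformizer and $q$ the cardinality of the residue field. Let $T$ be a split maximal torus, $B=TN$ a Borel subgroup, $K=G(O)$, and $\Iw\subset K$ the Iwahori subgroup attached to $B$. We write $R\supset R^+$ for the roots and the positive roots, and $W$ for the Weyl group. If $L$ is a Levi subgroup or a split endoscopic group, with roots $R_L\subset R$ and Weyl group $W_L$, then
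$$W^L=\{w\in W:\ wR^+\supset R_L\cap R^+\}$$
is a set of representatives of $W_L\bs W$.

Put $Y=X_*(T/Z)$ and $V={\rm Hom}(Y,\R)$. Let $X$ be the set of unramified characters of $T$ that agree with $\chi_u$ on $Z$. It is an affine variety, and a torsor under ${\rm Hom}(Y,\C^*)$. For $\lambda\in X_*(T)$ we put $\lambda(t)=t(\lambda(\varpi))$. The quotient $\lambda(t/t')$ depends only on the image of $\lambda$ in $Y$. The {\it real part} $\nu(t)\in V$ is defined by $|\lambda(t)|=q^{\langle\nu(t),\lambda\rangle}$. We say that $t$ is {\it dominant} if $|\alpha^\vee(t)|\geq1$ for all $\alpha\in R^+$.

The {\it exponents} of a representation $\pi$ of finite length are the unramified characters of $T$ in its normalized Jacquet module $\pi_N$. They are counted with their multiplicities $e(t,\pi)$. For instance, the exponent $\delta_B^{-1/2}$ of the trivial representation is dominant.

\subsection{Regular functions}
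For $\lambda\in X_*(T)$ strictly dominant and $a=\lambda(\varpi)$, put $\theta_\lambda=\delta_B(a)^{-1/2}e_\Iw\,a\,e_\Iw$. We use two standard facts.

-- The projection $\pi^\Iw\to(\pi_N)^{T(O)}$ is an isomorphism, and carries $\theta_\lambda$ to the action of $a$ ([Ca, \S2]).

-- Every element of $\Iw a\Iw$ is conjugate to an element of $aT(O)$ ([Fl]). In particular it is strongly regular.

Call a polynomial function $\psi$ on $X$ {\it regular} if it is a linear combination of strictly dominant $\lambda$. Let $\varphi_\psi$ be the same combination of the $\theta_\lambda$, made equivariant under $Z$. It acts on $\pi^\Iw$ with eigenvalues $\psi(t)$, where $t$ runs over the exponents of $\pi$. We put $(w\psi)(t)=\psi(w^{-1}t)$.

Let $H$ be an endoscopic datum that splits at $u$. An admissible isomorphism of split tori identifies the lattices $Y$ of $G$ and $H_1$. Together with the $L$-embedding, it also identifies their varieties $X$. We normalize the transfer factor so that the fundamental lemma holds with constant $1$.

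\begin{lemma}\label{transfer}
The function $\sum_{w\in W^H}\varphi^H_{w\psi}$ is a transfer of $\varphi_\psi$. The transfer of $\varphi_\psi$ to a datum that does not split at $u$ is zero.
\end{lemma}

\begin{proof}
The orbital integrals of these functions vanish outside the split maximal tori. This gives the second assertion. On a split torus a stable class is a single conjugacy class, and the transfer factor for normalized orbital integrals is the unramified character that identifies the two varieties $X$ ([LS]). The Fourier transform of the normalized orbital integral on $T$ is the trace on the principal series. For both functions this trace vanishes at ramified characters, and equals $\sum_{w\in W}\psi(w^{-1}t)$ at $t\in X$.
\end{proof}

\subsection{Dominant exponents}
Let $T_{ad}$ be the maximal torus of the adjoint group that corresponds to $T$.

\begin{lemma}\label{dominant}
Let $t$ be dominant and let $\pi_t$ be the $K$-spherical constituent of $i_B(t)$. The irreducible representations that have $t$ as an exponent are the conjugates of $\pi_t$ under $T_{ad}$. The sum of $e(t,\pi)$ over their isomorphism classes is $|\Stab_W(t)|$.
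\end{lemma}

\begin{proof}
Embed $G$ in a split group $\tilde G=\tilde TG$ with the same derived group and whose centre is a torus, and extend $t$ to an unramified character of $\tilde T$. Then $\tilde G$ acts on $i_B(t)$. By Kato's criterion ([Kat, Th.~2.4]), every non-zero $\tilde G$-subrepresentation contains the spherical vector. Its hypotheses hold because $t$ is dominant and, the centre being connected, the stabilizer of the extended character in $W$ is generated by the reflections in the roots $\alpha$ with $\alpha^\vee(t)=1$.

An irreducible $\pi$ with exponent $t$ embeds in $i_B(t)$. The sum of the $g\pi$, for $g\in\tilde T$, is stable under $\tilde G$. So one of the $g\pi$ has a $K$-fixed vector, and $\pi$ is conjugate to $\pi_t$. Conversely, all conjugates of $\pi_t$ have the same exponents. Each occurs once in $i_B(t)$, because $\pi_t$ does and $i_B(t)$ is invariant under $T_{ad}$. Finally $e(t,i_B(t))=|\Stab_W(t)|$.
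\end{proof}

\subsection{Intertwining operators}
Let $L\supset T$ be a Levi subgroup over $F_u$, and put $B_L=B\cap L$ and $\Iw_L=\Iw\cap L$. For a parabolic subgroup $P=LN_P$, let $R_P$ be the set of roots of $N_P$. For a representation $\sigma$ of $L$ of finite length, evaluation at representatives in $K$ of the elements of $W^L$ gives
\begin{equation}\label{blocks}
i_P(\sigma)^\Iw=\bigoplus_{w\in W^L}\sigma^{\Iw_L}.
\end{equation}
In the compact picture, this identification does not change when $\sigma$ is twisted by an unramified character.

\begin{lemma}\label{triang}
On {\rm(\ref{blocks})} the operators $\theta_\lambda$ are block triangular, for an order on $W^L$ that depends only on $P$. Their diagonal blocks are the $\theta^L_{w\lambda}$.
\end{lemma}

\begin{proof}
We have $(\theta_\lambda\phi)(w)=\delta_B(a)^{-1/2}\int_{N(O)}\phi(wna)\,dn$. The point $Pwna$ lies in the Schubert cell $P\bs PwB$, so its reduction modulo $\varpi$ lies in the closure of that cell. Since $Pw'\Iw$ is the set of points that reduce into the cell of $w'$, the operator is triangular for the closure order.

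Write $n=n_1n_2$, with $wn_1w^{-1}\in P$ and $wn_2w^{-1}$ in the unipotent radical opposite to $N_P$. The reduction stays in the cell of $w$ exactly when $a^{-1}n_2a$ is integral. The volume of the set of such $n_2$, multiplied by $\delta_B(a)^{-1/2}\delta_P(waw^{-1})^{1/2}$, is $\delta_{B_L}(waw^{-1})^{-1/2}$. This gives the diagonal block.
\end{proof}

Let $J_{P'|P}$ be the standard intertwining operator, for the measures that give volume $1$ to integral points. For a spherical $\sigma$ with parameter $t$, it acts on normalized spherical vectors by $\prod_{\alpha\in R_P\setminus R_{P'}}c_\alpha(t)$ ([Ca, Th.~3.1]), where
$$c_\alpha(t)=\frac{1-q^{-1}\alpha^\vee(t)}{1-\alpha^\vee(t)}.$$
Put
$$j^w_{P'|P}(t)=\prod_{\alpha\in(R_P\setminus R_{P'})\cap wR^+}c_\alpha(t)\,c_{-\alpha}(t).$$

Call $t$ {\it $L$-generic} if the sets $w^{-1}W_Lt$, for $w\in W^L$, are disjoint, and $\alpha^\vee(t)\notin\{1,q,q^{-1}\}$ for $\alpha\notin R_L$. Suppose that $\sigma\subset i^L_{B_L}(t)$ with $t$ $L$-generic. The diagonal blocks in Lemma \ref{triang} then have disjoint joint spectra. So there is a unique operator $E_P(\sigma)$ on (\ref{blocks}) whose diagonal blocks are the identity and which satisfies
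$$E_P(\sigma)\,\theta_\lambda=\Big(\bigoplus_w\theta^L_{w\lambda}\Big)E_P(\sigma)\quad\text{for all }\lambda.$$
It is triangular for the same order, functorial in $\sigma$, and holomorphic in the parameters.

\begin{lemma}\label{diag}
The operator $E_{P'}(\sigma)J_{P'|P}(\sigma)E_P(\sigma)^{-1}$ is block diagonal. Its block of index $w$ is the function $j^w_{P'|P}$, acting on $\sigma^{\Iw_L}$ through the action of $T$ on the Jacquet module.
\end{lemma}

\begin{proof}
It commutes with the operators $\bigoplus_w\theta^L_{w\lambda}$, so it is block diagonal.

Suppose first that $L=T$. We use the linear forms of [Ca, \S3]. By Lemma \ref{triang} for the Borel subgroup $wBw^{-1}$, whose closed cell is that of $w$, the form $\phi\mapsto(J_{wBw^{-1}|P}\,\phi)(w)$ is an eigenform of the $\theta_\lambda$ with eigenvalue $w^{-1}t$. It takes the value $1$ on the basis vector of index $w$. So it is the row of index $w$ of $E_P(t)$. The assertion follows from the product formula
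$$J_{wBw^{-1}|P'}\,J_{P'|P}=j^w_{P'|P}(t)\,J_{wBw^{-1}|P}.$$

In general, by functoriality and continuity, we may suppose that $\sigma=i^L_{B_L}(t)$ and that $t$ is $T$-generic. Then $i_P(\sigma)=i_{B_LN_P}(t)$. By uniqueness,
$$E_{B_LN_P}(t)=\Big(\bigoplus_wE^L_{B_L}(t)\Big)E_P(\sigma),$$
and likewise for $P'$. By the first case, the block of index $w$ acts on the line of exponent $x^{-1}t$, for $x\in W_L$, by $j^{xw}_{P'|P}(t)$. This equals $j^w_{P'|P}(x^{-1}t)$, because $R_P\setminus R_{P'}$ is stable under $W_L$.
\end{proof}

\section{The limit formula}

We fix $f\in\CC(G)$ and a maximal $F$-torus $T$ of $M_0$.

\subsection{The choice of the place}
We say that an assertion holds {\it for all good $u$} if there is a finite separable extension $F'/F$ such that it holds for almost all places that split completely in $F'$. The extension and the exceptional places may depend on $f$, but not on the data chosen later at $u$. By Chebotarev's theorem, finitely many such assertions hold simultaneously at some place. For all good $u$ the torus $T$ splits and $f=f^u\otimes e_K$. We use the notation of Section 3, and regard $V_L$ as a subspace of $V$.

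For a spherical function $h$ at $u$, with Satake transform $\hat h$, we have a finite expansion
$$I^G(f^u\otimes h)=\sum_{t\in X/W}\hat h(t)\,I^G_t(f).$$
When $SI^G$ is defined, (\ref{defS}) and induction give a similar expansion, with coefficients $SI^G_t(f)$. For a Levi subgroup $L$ and $t\in X/W_L$ we put
$$I^L_t(f)=\sum_{\chi_L}I^L_t(f_{L,\chi_L}),\qquad SI^L_t(f)=\sum_{\chi_L}SI^L_t(f_{L,\chi_L}).$$
These sums are finite: $\chi_L$ has bounded ramification, its component at $u$ is determined by $t$, and $Z_L(F)Z_L(F_u)\bs Z_L(\A)$ is compact. Explicitly, $I^L_t(f)$ is the sum of $a^L(\pi)\tr\pi^u(f^u_L)$ over the $\pi$ such that $\pi_u$ is spherical with parameter $t$.

\begin{lemma}\label{place}
For all good $u$, all $L$ and all $t\in X$ that are dominant for $L$,
$$\sum_\pi a^L(\pi)\,e(t,\pi_u)\tr\pi^u(f^u_L)=|\Stab_{W_L}(t)|\ I^L_t(f).$$
\end{lemma}

\begin{proof}
The adjoint group is used in a similar way in [MW3, X]. Our extension $F'$ will not depend on the central character, so we may take $L=G$. By Lemma \ref{dominant} and linear independence of characters, it suffices to show that $I^G(f^u\otimes\varphi)$, for $\varphi$ in the Iwahori--Hecke algebra, is unchanged when $\varphi$ is conjugated by $T_{ad}(F_u)$.

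Let $U=\prod U_v$ be a compact open subgroup of $T_{ad}(\A)$ that fixes $f$, and let $d_0$ be the degree of $G_{sc}\to G_{ad}$. The group $C=T_{ad}(\A)/T_{ad}(F)T_{ad}(\A)^{d_0}U$ is finite. Let $F_0$ be a Galois splitting field of $T$. The cocharacters in a basis of $X_*(T_{ad})$, followed by the norm, give homomorphisms from the id\`ele class group of $F_0$ to $C$. Let $F'$ be the class field of their common kernel. If $u$ splits in $F'$, then $T_{ad}(F_u)\subset T_{ad}(F)T_{ad}(\A)^{d_0}U$.

The first factor preserves $I^G$. So does the second, which acts by inner automorphisms. The third fixes $f^u\otimes\varphi$, because $T_{ad}(O)$ acts trivially on the Iwahori--Hecke algebra.
\end{proof}

\subsection{Statement of the formula}\label{statement}
Fix a $W$-invariant scalar product on $V$ and a dominant $t_0\in X$, with real part $\nu_0$. A {\it pair} $(Q,\lambda)$ consists of a polynomial $Q$ on $X$ with $Q(t_0)=1$ and a strictly dominant $\lambda\in Y$. An assertion holds for a {\it general pair} if it holds under finitely many conditions of the following kinds:

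(i) $Q$ vanishes on a given closed subvariety of $X$ that does not contain $t_0$;

(ii) $\langle\xi,\lambda\rangle\neq0$, for a given non-zero $\xi\in V$;

(iii) $\langle\xi,\lambda\rangle>0$, for a given $\xi\in V$ with $(\xi,\nu_0)>0$.

\noindent Finitely many such conditions can always be met. Indeed, identify $V$ with $Y\otimes\R$. Then $\nu_0$ is in the closed dominant chamber, and we may take for $\lambda$ a multiple of a generic rational point of the open chamber close to $\nu_0$. For large $\ell$ the polynomial
$$\psi_\ell(t)=Q(t)\,\lambda(t/t_0)^\ell$$
is regular, and we put $f_\ell=f^u\otimes\varphi_{\psi_\ell}$.

Let $L$ be a Levi subgroup, and write $\mu_L$ for the image in $\ga_L$ of $\mu\in Y$. A set of roots $\Phi\subset R$ is {\it free}, or is a {\it basis}, if the family $(\beta^\vee_L)_{\beta\in\Phi}$ is linearly independent, or is a basis of $\ga_L$. For a basis $\Phi$, let $\vol(\Phi)$ be the covolume of the lattice spanned by this family, and write $\mu_L=\sum b_\beta\beta_L^\vee$. For $\eps\in V_L$ put
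$$\eta_\eps(\Phi,\mu)=\begin{cases}\prod_{\beta\in\Phi}(-\sgn b_\beta)&\text{if }b_\beta\langle\eps,\beta^\vee\rangle<0\text{ for all }\beta\in\Phi,\\0&\text{otherwise.}\end{cases}$$
Let $\eta(\Phi,\mu)$ be its mean over the unit sphere of $V_L$. For $L=G$ the only basis is empty and $\eta=1$.

Let $\Omega\subset X\times Y$ be the $W$-orbit of $(t_0,\lambda)$. We define a $W_L$-invariant function on $X$, of finite support, by
\begin{equation}\label{defk}
k_L^G(t)=\sum_{\mu:\,(t,\mu)\in\Omega}\ \sum_\Phi\eta(\Phi,\mu).
\end{equation}
Here $\Phi$ runs over the bases such that $\langle\beta,\mu\rangle>0$ and $\beta^\vee(t)=1$ for all $\beta\in\Phi$. Finally put
\begin{equation}\label{defB}
\BB^G(f)=\sum_{L\neq G}\frac1{|W(L)|}\sum_{t\in X/W_L}k_L^G(t)\,I_t^L(f).
\end{equation}

\begin{theo}\label{limit}
For all good $u$, every dominant $t_0$ and a general pair,
$$\lim_{\ell\to\infty}J^G(f_\ell)=|\Stab_W(t_0)|\ I^G_{t_0}(f)+\BB^G(f).$$
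\end{theo}

The proof occupies the rest of the section.

\subsection{The geometric side}
\begin{lemma}\label{geom}
For a general pair and large $\ell$, the function $f_\ell$ satisfies the hypothesis of Proposition \ref{spec}, and the left side of {\rm(\ref{speceq})} is $J^G(f_\ell)$.
\end{lemma}

\begin{proof}
Suppose that $f_\ell(x^{-1}yx)\neq0$, with $y\in P(F)N_P(\A)$ and $P$ proper. The determinant $\Delta$ of ${\rm Ad}(y)$ on the Lie algebra of $N_P$ belongs to $F^*$. At $v\neq u$ it is a product of eigenvalues of ${\rm Ad}(g)$, for some $g$ in the support of $f$ at $v$. Hence $\sum_{v\neq u}\log|\Delta|_v$ is bounded in terms of $f$, and so is $\log|\Delta|_u$.

On the other hand, $y_u$ is conjugate modulo $Z$ to an element of $\lambda'(\varpi)T(O)$, where $\lambda'-\ell\lambda$ lies in a finite set determined by $Q$. It is regular, so its centralizer lies in $P$. Therefore $|\Delta|_u=q^{-\langle\xi,\lambda'\rangle}$, where $\xi\neq0$ is the sum of the roots in the unipotent radical of a conjugate of $P$ that contains $T$. If $\langle\xi,\lambda\rangle\neq0$ for all such $\xi$, this is impossible for large $\ell$.

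The elements of $G(F)$ that contribute are thus in no proper parabolic subgroup. They are strongly regular, because of the place $u$, and so they are elliptic.
\end{proof}

\subsection{Weighted characters of regular functions}
Fix $L$, $P\in\mathcal P(L)$ and $\pi$ with $a^L(\pi)\neq0$. We may suppose that $\pi_u$ has a non-zero $\Iw_L$-fixed vector. Let $\TT$ be the image of $iV_L$ in the group of characters of $L(\A)$. It is a compact torus. The exponents of $\pi_{u,z}$ are the twists $t_z$ of the exponents $t$ of $\pi_u$, where $\mu(t_z/t)=q^{-\langle z,\mu\rangle}$. They are $L$-generic for generic $z\in V_{L,\C}$, since the stabilizer in $W$ of such a $z$ is $W_L$.

The Euler product gives $M_{P'|P}(\pi_z)=M^u_{P'|P}(z)\otimes J_{P'|P}(\pi_{u,z})$, with $M^u_{P'|P}$ meromorphic. For $w\in W^L$ and an exponent $t$ of $\pi_u$, let $C^{w,t}(z)$ be the limit of the $(G,L)$-family
\begin{equation}\label{family}
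\tr\big(M^u_{P'|P}(z)^{-1}M^u_{P'|P}(z+\Lambda)\,i_P(\pi^u_z,f^u)\big)\ \frac{j^w_{P'|P}(t_{z+\Lambda})}{j^w_{P'|P}(t_z)}.
\end{equation}
This function is meromorphic. Near $\TT$ its poles lie on hypersurfaces $\langle z,\alpha^\vee\rangle={\rm const}$, with $\alpha\notin R_L$, because the same is true of $J_{P'|P}$, of $j^w_{P'|P}$ and of their inverses.

\begin{prop}\label{weighted}
For every regular polynomial $\psi$,
$$\tr\big(\MM_L(\pi_z,P)\,i_P(\pi_z,f^u\otimes\varphi_\psi)\big)=\sum_{w\in W^L}\sum_t\psi(w^{-1}t_z)\,C^{w,t}(z),$$
where $t$ runs over the exponents of $\pi_u$.
\end{prop}

\begin{proof}
We may suppose that $z$ is generic. On vectors fixed by $\Iw$, Lemma \ref{diag} gives $M_{P'|P}(\pi_z)=E_{P'}(z)^{-1}D_{P'}(z)E_P(z)$, where $D_{P'}(z)$ is block diagonal with blocks $M^u_{P'|P}(z)\otimes j^w_{P'|P}$. Multiply the family that defines $\MM_L(\pi_z,P)$ on the right by $E_P(z+\Lambda)^{-1}E_P(z)$. This factor is independent of $P'$ and tends to $1$, so the limit does not change. The new family is
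$$E_P(z)^{-1}\,D_{P'}(z)^{-1}\,U_{P'}\,D_{P'}(z+\Lambda)\,E_P(z),\qquad U_{P'}=E_{P'}(z)E_{P'}(z+\Lambda)^{-1}.$$
The operator $E_P(z)\,i_P(\pi_z,f^u\otimes\varphi_\psi)\,E_P(z)^{-1}$ is block diagonal, with blocks $i_P(\pi^u_z,f^u)\otimes w\psi$. The operator $U_{P'}$ is triangular and its diagonal blocks are the identity, so it disappears when we take the trace. What remains is the sum over $w$ and $t$ of $\psi(w^{-1}t_z)$ times (\ref{family}).
\end{proof}

Put
$$m(x)=\Big(\frac x{x-q^{-1}}-\frac x{x-1}\Big)\log q .$$
The function $y\mapsto m(q^{-y})$ has a simple pole of residue $1$ at $y=0$.

\begin{lemma}\label{split}
Suppose that $w^{-1}t$ is dominant. Then
$$C^{w,t}(z)=\sum_{\Phi\subset wR^+\ {\rm free}}A_\Phi(z)\prod_{\beta\in\Phi}m(\beta^\vee(t_z)),$$
where the $A_\Phi$ are holomorphic near $\TT$. If $\Phi$ is a basis, then $A_\Phi(z)=\vol(\Phi)\tr\pi_z^u(f^u_L)$.
\end{lemma}

\begin{proof}
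The exponent $t$ is dominant for $L$. By Lemma \ref{dominant}, $\pi_u$ is the conjugate of a spherical representation by an element of the adjoint torus of $L$, which lifts to some $g\in T_{ad}(F_u)$. The operator
$$N_{P'}(z)=M^u_{P'|P}(z)\prod_{\alpha\in R_P\setminus R_{P'}}c_\alpha(t_z)$$
is, up to a constant, the restriction of $M_{P'|P}(\pi_z)$ to the vectors fixed by $gKg^{-1}$. So it is holomorphic and invertible near $\TT$. Thus (\ref{family}) is the product of the holomorphic family
$$\tr\big(N_{P'}(z)^{-1}N_{P'}(z+\Lambda)\,i_P(\pi_z^u,f^u)\big)$$
and of the family $\prod_{\alpha\in R_P\setminus R_{P'}}d_\alpha(t_{z+\Lambda})/d_\alpha(t_z)$. Here $d_\beta=c_{-\beta}$ and $d_{-\beta}=c_{-\beta}^{-1}$, for $\beta\in wR^+$.

The second family is a product, over the roots $-\alpha$ of $P'$, of functions of $\langle\Lambda,-\alpha^\vee\rangle$. For each $\beta\in wR^+\setminus R_L$, exactly one of the roots $\alpha=\pm\beta$ lies in $R_P$. In both cases the derivative at $0$ of the corresponding function is $m(\beta^\vee(t_z))$. By [A2, Lemma 7.1] and multilinearity, the limit of such a family is
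$$\sum_{\Phi\subset wR^+\ {\rm basis}}\vol(\Phi)\prod_{\beta\in\Phi}m(\beta^\vee(t_z)).$$
The families it induces on the Levi subgroups between $L$ and $G$ have limits of the same form, with smaller free sets $\Phi$. We conclude by the formula for the limit of a product of two families ([A1, Lemma 6.3]). In that formula the coefficient of the term attached to $G$ is the value of the first family at $\Lambda=0$, which is $\tr\pi_z^u(f^u_L)$.
\end{proof}

\subsection{Passage to the limit}
We take $\eps\in V_L$ small, with $\langle\eps,\alpha^\vee\rangle\neq0$ for all $\alpha\notin R_L$.

\begin{lemma}\label{fourier}
Let $\Phi$ be free, with $|\beta^\vee(t)|\geq1$ for $\beta\in\Phi$, and let $A$ be holomorphic near $\TT$. Let $\mu\in Y$ be such that $\mu_L$ lies in no proper subspace of $\ga_L$ spanned by images of coroots. As $\ell\to\infty$, the integral
$$\int_{\eps+\TT}A(z)\,q^{-\ell\langle z,\mu\rangle}\prod_{\beta\in\Phi}m(\beta^\vee(t_z))\,dz$$
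tends to $0$ if $\Phi$ is not a basis. If $\Phi$ is a basis, it equals
$$\vol(\Phi)^{-1}\,\eta_\eps(\Phi,\mu)\sum_{z_1}A(z_1)\,q^{-\ell\langle z_1,\mu\rangle}+o(1),$$
where $z_1$ runs over the finitely many points of $\TT$ at which $\beta^\vee(t_{z_1})=1$ for all $\beta\in\Phi$.
\end{lemma}

\begin{proof}
Expand in characters of $\TT$ on $\eps+\TT$. The coefficients of the product over $\Phi$ are bounded, by the geometric series for $m$ and the freeness of $\Phi$. Those of $A$ are absolutely summable. By dominated convergence we may suppose that $A$ is a character. If $\Phi$ is not a basis, then $\mu_L$ is outside its span, and the integral is zero for large $\ell$.

If $\Phi$ is a basis, pass to a finite cover of $\TT$ that is a product of circles in the coordinates $y_\beta=\langle z,\beta^\vee\rangle$. Then $dz=\vol(\Phi)^{-1}\prod dy_\beta/2\pi i$ and $\langle z,\mu\rangle=\sum b_\beta y_\beta$, with all $b_\beta\neq0$. The integral is a product of integrals in one variable. In each of them move the contour slightly, to a line on which $b_\beta\,{\rm Re}\,y_\beta>0$. There the integral tends to $0$. The only poles that can be crossed are those on the imaginary axis, where $\beta^\vee(t_z)=1$. They are crossed exactly when $b_\beta\langle\eps,\beta^\vee\rangle<0$, and their residues are counted with the sign $-\sgn b_\beta$.
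\end{proof}

\begin{proof}[End of the proof of Theorem \ref{limit}]
By Lemma \ref{geom}, $J^G(f_\ell)$ is given by the right side of (\ref{speceq}). The level of $f_\ell$ depends neither on the pair nor on $\ell$, so a fixed finite set of orbits $\{\pi_z\}$ contributes. The integral over an orbit is the integral over $\TT$ divided by the order of the stabilizer of $\pi$. Its integrand is holomorphic near $\TT$, so we may move the contour to $\eps+\TT$. We choose $\eps$ after $\lambda$. By Proposition \ref{weighted} we obtain a finite sum, over $w\in W^L$ and the exponents $t$ of $\pi_u$, of the integrals
\begin{equation}\label{term}
\int_{\eps+\TT}Q(w^{-1}t_z)\,\lambda(w^{-1}t_z/t_0)^\ell\,C^{w,t}(z)\,dz .
\end{equation}
The set of the $w^{-1}t_z$, for $z\in V_{L,\C}$, is a translate of a subtorus, hence is closed in $X$. There are three cases.

1) This set does not contain $t_0$. We require $Q$ to vanish on it. Then (\ref{term}) is zero.

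2) We have $w^{-1}t_{z_0}=t_0$ with ${\rm Re}\,z_0\neq0$. Put $\xi=-w^{-1}{\rm Re}\,z_0$, so that $\nu_0=w^{-1}\nu(t)+\xi$. Since $\pi_u$ has a unitary central character, $\nu(t)$ is in the span of $R_L$. This span is orthogonal to $V_L$, which is fixed by $W_L$. Hence $(\xi,\nu_0)=(\xi,\xi)>0$, and we may require $\langle\xi,\lambda\rangle>0$. On the contour,
$$|\lambda(w^{-1}t_z/t_0)|=q^{-\langle\xi,\lambda\rangle-\langle\eps,w\lambda\rangle},$$
which is less than $1$ for small $\eps$. So (\ref{term}) tends to $0$.

3) We have $w^{-1}t_{z_0}=t_0$ with $z_0\in\TT$. Then $w^{-1}t$ is dominant, and $\lambda(w^{-1}t_z/t_0)=q^{-\langle z-z_0,w\lambda\rangle}$. Lemma \ref{split} applies. So does Lemma \ref{fourier} with $\mu=w\lambda$, under conditions of kind (ii). We require $Q$ to vanish at those of the finitely many points $w^{-1}t_{z_1}$ that differ from $t_0$. Then (\ref{term}) tends to
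$$\sum_\Phi\eta_\eps(\Phi,w\lambda)\sum_{z_1\in\TT,\ t_{z_1}=wt_0}\tr\pi^u_{z_1}(f^u_L),$$
where $\Phi$ runs over the bases contained in $\{\beta\in wR^+:\beta^\vee(wt_0)=1\}$.

We now sum over $t$ and over the orbits. The integral attached to $L$ in (\ref{speceq}) tends to
$$\sum_{w\in W^L}\sum_\Phi\eta_\eps(\Phi,w\lambda)\sum_\pi a^L(\pi)\,e(wt_0,\pi_u)\tr\pi^u(f^u_L).$$
This limit does not depend on the direction of $\eps$, so we may replace $\eta_\eps$ by its mean $\eta$. By Lemma \ref{place} the inner sum is $|\Stab_{W_L}(wt_0)|\,I^L_{wt_0}(f)$. Now $W_L$ acts freely on $\Omega$, and the $(wt_0,w\lambda)$ with $w\in W^L$ represent its orbits. The limit is therefore $\sum_{t\in X/W_L}k_L^G(t)I_t^L(f)$. For $L=G$ it is $|\Stab_W(t_0)|\,I^G_{t_0}(f)$.
\end{proof}

\section{Proof of the stabilization}

We argue by induction on the number of roots, and suppose that Theorem \ref{main} is known for groups with fewer roots than $G$. We take $u$ to split the finitely many endoscopic data, of $G$ and of its Levi subgroups, to which $f$ or a constant term of $f$ can have a non-zero transfer.

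\subsection{The terms coming from Levi subgroups}
The coroots of a basis $\Phi$ are characters of the torus $\ZZ_L^G$, and their common kernel is finite. Let $n_L^G(\Phi)$ be its order. For $G$ quasi-split, define $sk_L^G$ by (\ref{defk}), with $\eta(\Phi,\mu)$ replaced by $\eta(\Phi,\mu)/n_L^G(\Phi)$. Define $S\BB^G(f)$ by (\ref{defB}), with $sk_L^G$ and $SI^L_t$ in place of $k_L^G$ and $I^L_t$.

These definitions make sense for a finite union $\Omega$ of orbits, and are additive in $\Omega$. For an endoscopic group $H$ of $G$ we use the same set $\Omega$ and the same scalar product as for $G$. Both are $W$-invariant, so the choice of the identification of tori does not matter.

\begin{lemma}\label{comb}
With the notation of \ref{levi}, $\ \sum_s\iota_{L'}(G,H_s)\,sk_{L'}^{H_s}(t)=k_L^G(t)$.
\end{lemma}

\begin{proof}
This is the argument of [A3]. Since $L'$ is elliptic, $V_{L'}=V_L$, so the numbers $\eta(\Phi,\mu)$ are the same for $H_s$ and for $G$. Fix $\mu$ and a basis $\Phi$ occurring in (\ref{defk}). The set $\Phi$ consists of roots of $H_s$ exactly when $\beta^\vee(s)=1$ for all $\beta\in\Phi$. These coroots define an isogeny from $\ZZ_L^G$ onto $(\C^*)^\Phi$, so there are $n_L^G(\Phi)$ such elements $s$. For each of them the isogeny factors through $\ZZ_{L'}^{H_s}$. Hence $H_s$ is elliptic, and comparing degrees gives
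$$\iota_{L'}(G,H_s)\,n_{L'}^{H_s}(\Phi)^{-1}=n_L^G(\Phi)^{-1}.$$
The coefficient of $\eta(\Phi,\mu)$ on the left is therefore $1$.
\end{proof}

\begin{prop}\label{boundary}
$\BB^G(f)=\sum_H\iota(G,H)\,S\BB^H(f^H)$.
\end{prop}

\begin{proof}
Apply Proposition \ref{desc}b) to the function given by $b(H,H)=0$ and, for $L'\neq H$, by
$$b(H,L')=\sum_{t\in X/W_{L'}}sk^H_{L'}(t)\,SI_t^{L'}(f^H).$$
The forms $SI^{L'}$ are stable by induction. By Proposition \ref{desc}a), only the proper Levi subgroups $L$ that come from $G$ contribute. For these, $SI_t^{L'}(f^{H_s})$ does not depend on $s$, and equals $\sum_{\chi_L}SI^{L'}_t\big((f_{L,\chi_L})^{L'}\big)$. Call this number $\Sigma_t^{L'}$. By Lemma \ref{comb}, the right side of the proposition is
$$\sum_{L\neq G}\frac1{|W(L)|}\sum_{L'}\iota(L,L')\sum_{t\in X/W_{L'}}k_L^G(t)\,\Sigma_t^{L'}.$$
Theorem \ref{main} for $L$, with a variable spherical function at $u$, gives
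$$I_t^L(f)=\sum_{L'}\iota(L,L')\sum_{t'\in W_Lt/W_{L'}}\Sigma_{t'}^{L'}.$$
Since $k_L^G$ is $W_L$-invariant, the proposition follows.
\end{proof}

\subsection{The induction}
We prove Theorem \ref{main} together with the following stable form of the limit formula.

\begin{prop}\label{slimit}
Let $G$ be quasi-split and $f\in\CC(G)$. For all good $u$, every invariant scalar product, every dominant $t_0$ and a general pair,
$$\lim_{\ell\to\infty}SJ^G(f_\ell)=|\Stab_W(t_0)|\ SI^G_{t_0}(f)+S\BB^G(f).$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{slimit} and Theorem \ref{main}]
Let $H$ be an endoscopic group of $G$ for which the proposition is known. Apply it to $f^H$ and $(wt_0,wQ,w\lambda)$, for each $w\in W^H$. The conditions that make these pairs general for $H$ are conditions of kinds (i), (ii), (iii) on $(Q,\lambda)$. Adding the results and using Lemma \ref{transfer}, we get
\begin{equation}\label{Hlimit}
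\lim_{\ell\to\infty}SJ^H\big((f_\ell)^H\big)=|\Stab_W(t_0)|\sum_{t\in Wt_0/W_H}SI^H_t(f^H)+S\BB^H(f^H).
\end{equation}
Here we used that each $t\in Wt_0$ is the first coordinate of $|\Stab_W(t_0)|$ elements of $\Omega$. Moreover, by Proposition \ref{ell}b),
\begin{equation}\label{ellid}
J^G(f_\ell)=\sum_H\iota(G,H)\,SJ^H\big((f_\ell)^H\big).
\end{equation}
Only the finitely many data of Proposition \ref{ell}a) occur in this sum, since those that do not split at $u$ are excluded by Lemma \ref{transfer}.

\medskip\noindent{\it The quasi-split case.} By induction (\ref{Hlimit}) holds for $H\neq G$. Solve (\ref{ellid}) for $SJ^G(f_\ell)$ and let $\ell$ tend to infinity. By Theorem \ref{limit}, (\ref{Hlimit}) and Proposition \ref{boundary}, the limit is
$$|\Stab_W(t_0)|\Big(I^G_{t_0}(f)-\sum_{H\neq G}\iota(G,H)\sum_{t\in Wt_0/W_H}SI_t^H(f^H)\Big)+S\BB^G(f).$$
By (\ref{defS}) the expression in parentheses is $SI^G_{t_0}(f)$. This proves Proposition \ref{slimit} for $G$.

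\medskip\noindent{\it Stability.} Suppose that the stable orbital integrals of $f$ vanish. Then so do those of $f^u$ and of the $f^u_L$. Thus $SJ^G(f_\ell)=0$ for all large $\ell$. Also $S\BB^G(f)=0$, because the $SI^L$ with $L\neq G$ are stable. Proposition \ref{slimit} gives $SI^G_{t_0}(f)=0$. The place $u$ does not depend on $t_0$, and every $W$-orbit in $X$ contains a dominant element. Hence $SI^G(f)=\sum_tSI^G_t(f)=0$.

\medskip\noindent{\it The general case.} We now know (\ref{Hlimit}) for all $H$, including $G^*$. Take the limit in (\ref{ellid}). The terms coming from Levi subgroups cancel by Proposition \ref{boundary}, and we are left with
$$I^G_{t_0}(f)=\sum_H\iota(G,H)\sum_{t\in Wt_0/W_H}SI^H_t(f^H).$$
Summing over $t_0\in X/W$ gives (\ref{stab}).
\end{proof}

\section{Proof of the correspondence}

We return to $G=GL_n$ and $G'=GL_r(D)$, and take for $Z$ the centre. We use the following results.

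(A) For $GL_n(F_v)$ and its inner forms, a representation parabolically induced from an irreducible unitary representation is irreducible. This is due to Bernstein and S\'echerre, and to [BHLS] for inner forms in characteristic $p$.

(B) The discrete series of $GL_m(\A)$ have multiplicity one. They are parametrized by the segments $\{\rho|\cdot|^{(a-1)/2},\dots,\rho|\cdot|^{(1-a)/2}\}$, with $\rho$ unitary and cuspidal ([Sh], [MW1]). A finite multiset of cuspidal representations is determined by almost all Satake parameters of the representation induced from it ([JS]). A multiset is a union of such centred segments in at most one way, so a multiset of discrete series is determined in the same manner.

(C) Only finitely many cuspidal representations of $G'(\A)$ have given components outside $S$ ([Ba1, Th.~3.2]).

(D) The characters of the square-integrable representations of the inner forms of $GL_m(F_v)$ satisfy the orthogonality relations on the elliptic set ([Ba1, Th.~5.3]).

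The next lemma is well known. We recall how it follows from (D).

\begin{lemma}\label{indep}
The characters of the irreducible representations of $G'(F_v)$ are linearly independent on the regular semisimple set.
\end{lemma}

\begin{proof}
By the Langlands classification and (A), the Grothendieck group is spanned by the representations induced from pairs $(L,\delta)$, with $\delta$ essentially square-integrable. Consider a relation on the regular set between their characters, with coefficients $b_{L,\delta}$ indexed by conjugacy classes of pairs. Among the $L$ that occur, take one with the fewest blocks. Restrict the relation to the regular elements that are elliptic in $L$. By the formula for induced characters, the character of $\sum_\delta b_{L,\delta}\sum_{w\in W(L)}w\delta$ vanishes on them. After separating central characters and twisting, (D) gives $b_{L,\delta}=0$. So the relation is trivial.
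\end{proof}

\begin{proof}[Proof of Theorem \ref{JL}]
We fix $D$ and argue by induction on $r$, following [Ba2]. Let $S$ contain the places where $D$ ramifies. Let $c$ be an irreducible unramified representation of $G(\A^S)=G'(\A^S)$ on which the centre acts by $\chi$. The only elliptic endoscopic group of $G$ or of $G'$ is $G$, and $\iota=1$. So Theorem \ref{main} says that $I^{G'}(f')=I^G(f)$ when $f'$ and $f$ have the same orbital integrals. Varying the spherical components, we obtain
\begin{equation}\label{JLid}
\sum_{\pi'^S\simeq c}a^{G'}(\pi')\tr\pi'_S(f'_S)=\sum_{\pi^S\simeq c}a^G(\pi)\tr\pi_S(f_S).
\end{equation}

\noindent{\it The right side.} The Levi subgroups that occur in (\ref{Idisc}) are the $M=GL_{n/k}^k$. The elements $w$ are the $(k-1)!$ cycles of length $k$ in a group of order $k!$, the determinant has absolute value $k$, and $\sigma=\sigma_0^{\otimes k}$. By (B), at most one pair $(k,\sigma_0)$ gives rise to $c$. By (A) and multiplicity one, $i_P(\mathcal A_\sigma)$ is irreducible, so $M_P(w)$ is a scalar of absolute value $1$. The right side of (\ref{JLid}) is thus $b\tr\Pi_S(f_S)$, with $\Pi$ irreducible and unitary. Either $\Pi$ is a discrete series with $\Pi^S\simeq c$ and $b=1$, or there is no such discrete series and $|b|\leq1/4$.

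\medskip\noindent{\it The left side.} By the induction hypothesis, the same reasoning applies to the terms $M\neq G'$. They contribute $b'\tr\Pi'_S(f'_S)$, with $\Pi'$ irreducible and $|b'|\leq1/4$. By (B), $b'=0$ if $c$ comes from a discrete series of $G(\A)$.

The remaining terms are the discrete series $\pi'$ with $\pi'^S\simeq c$, counted with their multiplicities ${\rm mult}(\pi')$. They are finite in number. For the cuspidal ones this is (C). The others are constituents of representations induced from cuspidal representations of proper Levi subgroups. By induction and (B) there are finitely many possibilities for the inducing representation, and each induced representation has finitely many constituents with given components outside $S$.

\medskip\noindent{\it Conclusion.} Both sides of (\ref{JLid}) are fixed finite sums, and $f'_S$ is any function with regular support. By Weyl's integration formula and Lemma \ref{indep}, we have, in the complexified Grothendieck group of $G'(F_S)$,
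$$\sum_{\pi'^S\simeq c}{\rm mult}(\pi')\,\pi'_S+b'\,\Pi'_S=\pm\,b\,\LJ(\Pi_S).$$
Here $\LJ(\Pi_S)=0$ if some component of $\Pi_S$ is not compatible.

If $c$ does not come from a discrete series of $G(\A)$, every multiplicity is an integer at most $1/2$, and so is zero. If $c$ comes from a discrete series $\Pi$, then $b'=0$ and $b=1$. When $\Pi$ is not everywhere compatible there is no $\pi'$. When it is, there is exactly one, it has multiplicity one, and $\pi'_S=\LJ(\Pi_S)$. Since $S$ may be taken arbitrarily large, this proves b) and c), and shows that the map in a) is well defined and surjective. It is injective by (B).
\end{proof}

\section{Appendix}

Propositions \ref{ell} and \ref{desc} are classical over number fields. We go through their proofs and indicate the inputs in characteristic $p$, which are the following.

-- Tate--Nakayama duality for tori, valid over all local and global fields.

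-- The vanishing of $H^1$ for simply connected semisimple groups over $F_v$ ([BT]) and over $F$ ([Har]). It yields Kottwitz's description of the $H^1$ of reductive groups in terms of $Z(\hat G)$ ([Th]).

-- The existence of rational points in the rational regular semisimple classes of a quasi-split simply connected group ([BS, 8.6]).

-- The transfer factors of [LS] and their product formula, constructed over function fields by Dillery ([Di]).

\medskip\noindent{\it Auxiliary data.} Take a $z$-extension $H_1$ that splits over the splitting field of $H$, and a bounded $L$-embedding. Let $T_1$ be the quotient of $H_1$ by its derived group. The restrictions of the embedding to the inertia groups outside $S$ define a character of $\prod_{v\notin S}T_1(O_v)$. Since $S$ is not empty, this compact group embeds in $T_1(F)\bs T_1(\A)$. Extending the character and twisting, we make the embedding unramified outside $S$.

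\medskip\noindent{\it Proposition \ref{ell}a).} At $v\in S$, the prescribed stable orbital integrals form a locally constant function on the strongly $G$-regular classes, with compact support modulo the centre. Conjugation is submersive there, so they are the stable orbital integrals of a function with regular support. At $v\notin S$, if $H$ is unramified, the transfer is given by the fundamental lemma for the full spherical Hecke algebra, which is proved in [BI] for every unramified group and every $p$. If $H$ is ramified at $v\notin S$, the transfer factor transforms under $G_{ad}(F_v)$ by a character that is non-trivial on hyperspecial subgroups. The transfer of a spherical function is then zero (cf.\ [Ko2, 7.5]).

The centralizers of the elements in the support of $f$ at $v\in S$ fall into finitely many conjugacy classes. If $f^H\neq0$, one of them is isomorphic to a maximal torus of $H$ over $F_v$. The splitting field of $H$ is thus a separable extension of bounded degree and bounded discriminant. There are finitely many such fields, and finitely many elliptic data for each.

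\medskip\noindent{\it Proposition \ref{ell}b).} The argument is that of [Lan] and [Ko2, \S\S6, 9]. Let $\gamma\in G^*(F)$ be elliptic and strongly regular, with centralizer $T_\gamma$. The corresponding class in $G$ is a homogeneous space of $G_{sc}$ whose stabilizers are tori, so no inseparability occurs. By the first two inputs, an adelic point of it is conjugate to a rational point if and only if its obstruction vanishes in the dual of the finite group $\mathfrak K(T_\gamma/F)$. By Fourier inversion on this group and the computation of orders in [Ko1, \S8], the sum of the orbital integrals over the rational classes is
$$\tau(G)\,\tau(T_\gamma)^{-1}\sum_{\kappa\in\mathfrak K(T_\gamma/F)}O^\kappa_\gamma(f).$$
By the third input, the pairs $(H,\gamma_H)$, with $\gamma_H$ an elliptic strongly $G$-regular stable class, map onto the pairs $(\gamma,\kappa)$. The fibres have $|{\rm Out}_G(H)|$ elements. The product formula gives $O^\kappa_\gamma(f)=SO_{\gamma_H}(f^H)$. All of this is equivariant under $Z$, and the identity follows by summation. The elements of $H$ that are not strongly $G$-regular contribute nothing, by the hypothesis on the support.

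\medskip\noindent{\it Proposition \ref{desc}.} The first assertion of a) follows from the descent formula for orbital integrals, since the transfer factors of $(G,H_s)$ restrict to those of $(L,L')$. For the second, suppose that $(f^{H_s})_{L'}$ has a non-zero stable orbital integral. Then at every place a maximal torus of $L$ transfers to $G$. So the class of $G$ in $H^1(F,G^*_{ad})$ comes locally everywhere from $H^1(F_v,L/Z(G^*))$. The sum of the Kottwitz invariants of these local classes has image zero in the group attached to $G^*_{ad}$. The map between the two groups is injective, because $\ZZ_L^G$ is connected. So the local classes come from a global one. By the Hasse principle for adjoint groups, $L$ comes from $G$.

The proof of b) in [A4] is a count in the dual group. Its only arithmetic input is the isomorphism $\ker^1(F,Z(\hat G))\simeq\ker^1(F,Z(\hat L))$. This holds over $F$ for the same reasons as over a number field, namely Chebotarev's theorem and the fact that $Z(\hat L)/Z(\hat G)$ is an induced torus.

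\section{Bibliography}

{\small
\begin{itemize}
\item[{[A1]}] J.~Arthur, The trace formula in invariant form, {\it Ann. of Math.} 114 (1981), 1--74.

\item[{[A2]}] J.~Arthur, On a family of distributions obtained from Eisenstein series II, {\it Amer. J. Math.} 104 (1982), 1289--1336.

\item[{[A3]}] J.~Arthur, Endoscopic $L$-functions and a combinatorial identity, {\it Canad. J. Math.} 51 (1999), 1135--1148.

\item[{[A4]}] J.~Arthur, A stable trace formula I, {\it J. Inst. Math. Jussieu} 1 (2002), 175--277; II, {\it Invent. Math.} 143 (2001), 157--220; III, {\it Ann. of Math.} 158 (2003), 769--873.

\item[{[A5]}] J.~Arthur, {\it The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\item[{[Ba1]}] A.~I.~Badulescu, Correspondance de Jacquet--Langlands pour les corps locaux de caract\'eristique non nulle, {\it Ann. Sci. ENS} 35 (2002), 695--747. We use the numbering of the arXiv version.

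\item[{[Ba2]}] A.~I.~Badulescu, Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations, with an appendix by N.~Grbac, {\it Invent. Math.} 172 (2008), 383--438.

\item[{[BHLS]}] A.~I.~Badulescu, G.~Henniart, B.~Lemaire, V.~S\'echerre, Sur le dual unitaire de $GL_r(D)$, {\it Amer. J. Math.} 132 (2010), 1365--1396.

\item[{[BI]}] S.~Bartling, K.~Ito, Close fields, affine Springer fibers and fundamental lemmas, preprint, arXiv:2603.18574.

\item[{[BRe]}] A.~I.~Badulescu, D.~Renard, Unitary dual of $GL(n)$ at archimedean places and global Jacquet--Langlands correspondence, {\it Compos. Math.} 146 (2010), 1115--1164.

\item[{[BRo]}] A.~I.~Badulescu, Ph.~Roche, Global Jacquet--Langlands correspondence for division algebras in characteristic $p$, {\it Int. Math. Res. Not.} (2017); arXiv:1302.5289.

\item[{[BS]}] A.~Borel, T.~A.~Springer, Rationality properties of linear algebraic groups II, {\it T\^ohoku Math. J.} 20 (1968), 443--497.

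\item[{[BT]}] F.~Bruhat, J.~Tits, Groupes alg\'ebriques sur un corps local III, {\it J. Fac. Sci. Univ. Tokyo} 34 (1987), 671--698.

\item[{[Ca]}] W.~Casselman, The unramified principal series of $p$-adic groups I, {\it Compositio Math.} 40 (1980), 387--406.

\item[{[Di]}] P.~Dillery, Rigid inner forms over local function fields, {\it Adv. Math.} 430 (2023); Rigid inner forms over global function fields, preprint, 2021.

\item[{[FK]}] Y.~Flicker, D.~Kazhdan, A simple trace formula, {\it J. Analyse Math.} 50 (1988), 189--200.

\item[{[Fl]}] Y.~Flicker, Regular trace formula and base change lifting, {\it Amer. J. Math.} 110 (1988), 739--764; Regular trace formula and base change for $GL(n)$, {\it Ann. Inst. Fourier} 40 (1990), 1--30.

\item[{[Hal]}] T.~Hales, On the fundamental lemma for standard endoscopy: reduction to unit elements, {\it Canad. J. Math.} 47 (1995), 974--994.

\item[{[Har]}] G.~Harder, \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III, {\it J. reine angew. Math.} 274/275 (1975), 125--138.

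\item[{[JL]}] H.~Jacquet, R.~P.~Langlands, {\it Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, 1970.

\item[{[JS]}] H.~Jacquet, J.~Shalika, On Euler products and the classification of automorphic forms II, {\it Amer. J. Math.} 103 (1981), 777--815.

\item[{[Kat]}] S.~Kato, Irreducibility of principal series representations for Hecke algebras of affine type, {\it J. Fac. Sci. Univ. Tokyo} 28 (1982), 929--943.

\item[{[Ko1]}] R.~Kottwitz, Stable trace formula: cuspidal tempered terms, {\it Duke Math. J.} 51 (1984), 611--650.

\item[{[Ko2]}] R.~Kottwitz, Stable trace formula: elliptic singular terms, {\it Math. Ann.} 275 (1986), 365--399.

\item[{[Lab]}] J.-P.~Labesse, Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable, {\it Duke Math. J.} 61 (1990), 519--530.

\item[{[Lan]}] R.~P.~Langlands, {\it Les d\'ebuts d'une formule des traces stable}, Publ. Math. Univ. Paris VII 13, 1983.

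\item[{[LL]}] J.-P.~Labesse, B.~Lemaire, {\it La formule des traces tordue pour un corps global de caract\'eristique $p>0$}, arXiv:2102.02517.

\item[{[LS]}] R.~P.~Langlands, D.~Shelstad, On the definition of transfer factors, {\it Math. Ann.} 278 (1987), 219--271.

\item[{[MW1]}] C.~M{\oe}glin, J.-L.~Waldspurger, Le spectre r\'esiduel de $GL(n)$, {\it Ann. Sci. ENS} 22 (1989), 605--674.

\item[{[MW2]}] C.~M{\oe}glin, J.-L.~Waldspurger, {\it D\'ecomposition spectrale et s\'eries d'Eisenstein}, Progr. Math. 113, 1994.

\item[{[MW3]}] C.~M{\oe}glin, J.-L.~Waldspurger, {\it Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.

\item[{[Sh]}] J.~Shalika, The multiplicity one theorem for $GL_n$, {\it Ann. of Math.} 100 (1974), 171--193.

\item[{[Th]}] N.~Q.~Th\u{a}ng, On Galois cohomology and weak approximation of connected reductive groups over fields of positive characteristic, {\it Proc. Japan Acad. Ser. A} 87 (2011), 203--208.
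\end{itemize}}

\end{document}
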